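# Condensation of the interacting Bose gas on Sierpinski carpet graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. P. Chen showed that the ideal Bose gas in an unbounded generalized Sierpinski carpet condenses exactly when the spectral dimension $d_s$ exceeds $2$, with critical density of order $\beta^{-d_s/2}$. We prove both statements for an interacting gas, in the thermodynamic limit at fixed coupling. The Bose–Hubbard model on a carpet graph, at any temperature and any finite repulsion $U$, condenses at high density if and only if $d_s>2$. Suppose that $d_s>2$ and that either the density or the ratio of $U$ to the density is small, which includes the dilute hardcore gas. Then the critical density at low temperature is comparable to $\beta^{-d_s/2}$, uniformly in $U$. The proofs also apply to $\mathbb Z^d$, $d\ge3$. In addition, we prove long-range order for the classical XY model on every transient carpet graph, which solves one of Chen's problems.

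## 1. Introduction

This paper concerns Bose–Einstein condensation (BEC) of interacting particles in a fractal medium. For an ideal gas, condensation is decided by the bottom of the spectrum of the Laplacian. On this basis Chen [Ch, Section 5] showed that three properties of an unbounded Sierpinski carpet are equivalent: $d_s>2$, transience of Brownian motion, and BEC at high density. He then proposed the Bose–Hubbard model on carpet graphs as the setting for an interacting theory [Ch, Section 8]. This leads to our question:

*When the particles repel each other, does the spectral dimension still decide whether the gas condenses, and at what density?*

**Notations.** The letters $c,C$ denote positive constants that may depend on the carpet and on auxiliary constants fixed earlier. Unless stated otherwise, they do not depend on the volume or on $\beta,\mu,U$. Distances and balls $B(x,r)$ refer to the maximum norm.

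### 1.1 Generalized Sierpinski carpet graphs

Divide $[0,1]^d$ into $l_F^d$ equal cubes, retain $m_F$ of them, and iterate. The limit $F$ is a *generalized Sierpinski carpet* (GSC) if the pattern satisfies the conditions of symmetry, connectedness, non-diagonality and included borders, as stated in [BBKT].

The graph $G_n=(V_n,E_n)\subset\mathbb Z^d$ has one vertex for each of the $m_F^n$ cubes of level $n$. Two vertices are adjacent when their cubes share a face. The increasing union $G_\infty$ is the *GSC graph*. We write $d_h=\log m_F/\log l_F$ for the Hausdorff dimension, $d_w$ for the walk dimension, and $d_s=2d_h/d_w$. We put $\alpha=d_h-d_w$, so that $d_s>2$ means $\alpha>0$.

We also allow $m_F=l_F^d$. In that case $G_n$ is a cube in $\mathbb Z^d$ and $d_s=d$.

### 1.2 Statement of the problem

On the bosonic Fock space over $\ell^2(V_n)$, with $n_x=a_x^\dagger a_x$, let
$$H=\sum_{xy\in E_n}(a_x^\dagger-a_y^\dagger)(a_x-a_y)+\frac U2\sum_x n_x(n_x-1)-\mu\sum_xn_x,\qquad U\in(0,\infty].$$
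The first term is the second quantization of the graph Laplacian $-\Delta$. The case $U=\infty$ is the hardcore gas, in which $n_x\le1$.

Let $\Xi=\operatorname{Tr}e^{-\beta H}$ with $0<\beta<\infty$, and let $\gamma(x,y)=\langle a_x^\dagger a_y\rangle$ in the Gibbs state. The density of particles in the constant mode is
$$\rho^0_n=|V_n|^{-2}\sum_{x,y}\gamma(x,y).$$
Given $\rho_{\rm tot}>0$, with $\rho_{\rm tot}<1$ if $U=\infty$, choose $\mu=\mu_n$ so that the mean density equals $\rho_{\rm tot}$. We say that **BEC occurs** if $\liminf_n\rho_n^0>0$.

### 1.3 Methodology

The quantity $\gamma(x,y)$ is the overlap of two measures on particle configurations. We bound it by moving one particle across each edge of a random path from $x$ to $y$. This scheme was used for hard spheres in [O1, O2]. Its antecedents are the paths with exponential intersection tails of [BPP] and the second moment arguments of [PS, AMMSS, GS].

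Three further ingredients are needed here.

1. We construct such paths on every transient carpet in the presence of defects. The defects need only be controlled on very sparse sets, as in the renormalization of random interlacements [Ra].
2. We obtain this control up to a constant multiple of the critical temperature. It comes from pointwise density bounds that are stable under weak external potentials, and uses no free energy asymptotics.
3. We find exactly independent fair coins inside the interacting gas, which makes the second moment computation elementary.

### 1.4 Main results

**Theorem 1.1 (Criterion for BEC).** *For every GSC graph the following are equivalent.*

1. *$d_s>2$.*
2. *Simple random walk on $G_\infty$ is transient.*
3. *For every $\beta$ and every $U\in(0,\infty)$, BEC occurs at all sufficiently high densities.*
4. *For every $U\in(0,\infty]$ and every sufficiently small density, BEC occurs for all large $\beta$.*
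5. *BEC occurs for some $(\beta,U,\rho_{\rm tot})$.*

**Theorem 1.2 (Critical density).** *Let $d_s>2$. There are $c_*,C_*>0$, depending only on the carpet, such that the following hold for all $\beta\ge1$ and $U\in(0,\infty]$.*

(i) *If $\rho_{\rm tot}\le c_*\beta^{-d_s/2}$, then $\rho_n^0\to0$.*

(ii) *If $\rho_{\rm tot}\ge C_*\beta^{-d_s/2}$ and $\min(\rho_{\rm tot},U/\rho_{\rm tot})\le c_*$, then $\liminf_n\rho^0_n\ge c_*\rho_{\rm tot}$.*

In particular, the critical temperature of the dilute hardcore gas is of order $\rho_{\rm tot}^{2/d_s}$. There are two complements.

- **Mott insulators (Proposition 7.1).** Near integer densities, condensation fails when $U/\rho_{\rm tot}$ is large. So the restriction in (ii) has the right form.
- **Classical XY model (Theorem 8.1).** Long-range order holds at low temperature on every transient GSC graph.

These statements may be compared with earlier work in flat space.

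- Reflection positivity gives BEC for hardcore bosons on $\mathbb Z^d$, $d\ge3$, at half filling [DLS, ALSSY]. A Gaussian domination argument for weak coupling on $\mathbb Z^d$ is proposed in [Sa]. Absence of BEC for $d\le2$ is proved in [SPW].
- The preprints [O1, O2] prove BEC for dilute hard spheres in $\mathbb R^3$, in the ground state and in the canonical ensemble. For exclusion distance $a$, the argument of [O2] requires a temperature of order at most $\rho a(\rho a^3)^{1/2}$. This is far below the expected critical order $\rho^{2/3}$, which Theorem 1.2 attains for the lattice gas. For upper bounds on the critical temperature in the continuum, see [NNSS].

None of these results is used below. We work on graphs and in the grand canonical ensemble. We do not determine the sharp constant in the critical density, and we do not settle Chen's problem on the hardcore gas at half filling.

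Section 2 recalls heat kernel estimates, and Section 3 constructs the random paths. Section 4 collects tools from quantum statistical mechanics. Sections 5 and 6 prove condensation for large and for bounded chemical potential. Section 7 completes the proofs of the main theorems. Section 8 treats the XY model and lists open problems.

## 2. Established results on Sierpinski carpet graphs

Let $X_t$ be the walk that crosses each edge at rate one, and let $p_t$ be its kernel. Put $\ell(t)=(1\vee t)^{1/d_w}$ and $v(t)=(1\vee t)^{d_s/2}$.

**Theorem 2.1 ([BB1]).** *On $G_\infty$, graph distance is comparable to $|x-y|$, balls of radius $r\geq1$ have volume comparable to $r^{d_h}$, and for $t\ge1\vee|x-y|$ the kernel $p_t(x,y)$ lies between two expressions of the form*
$$C\,t^{-d_s/2}\exp\big(-c(|x-y|^{d_w}/t)^{1/(d_w-1)}\big).$$

In [BB1] time is discrete. The version above follows by stability under bounded changes of weights [BB2] and by Poissonization, which also gives $p_t(x,y)\le Ce^{-c|x-y|}$ for $t\le|x-y|$. Integration in $t$ shows that the walk is transient exactly when $d_s>2$.

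From now on, $X_t$ and $p_t$ refer to $G_n$.

**Corollary 2.2.** *The following hold uniformly in $n$ and in $0<t\le l_F^{nd_w}$.*

(a) *We have $p_t(x,y)\le Cv(t)^{-1}e^{-c|x-y|/\ell(t)}$ and $p_t(x,x)\ge c/v(t)$. Moreover $P_x(\sup_{s\le t}|X_s-x|>R\ell(t))\le Ce^{-cR}$.*

(b) *For each $R$ there is $R'$ such that, if $|x-y|\le R\ell(t)$, the kernel killed outside $B(x,R'\ell(t))$ is at least $c/v(t)$ at $(x,y)$. Here $c$ depends on $R$ and on a lower bound for $t\wedge1$.*

(c) *The graph $G_n$, and the union of two copies of $G_n$ joined along a face, have spectral gap at least $c\,l_F^{-nd_w}$.*

*Proof.* Fold $G_\infty$ onto $G_n$ by reflections in the faces of the copies of $G_n$. An edge between two copies joins mirror images, so the folded walk is the walk on $G_n$. Summing Theorem 2.1 over preimages gives the kernel bounds. The exit bound then follows from the strong Markov property.

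Splitting a path at time $t/2$ shows that killing changes the kernel by at most $Ce^{-cR'}/v(t)$. This proves (b) for large $t$. For bounded $t$, follow a shortest path.

The lower bound at $t=l_F^{nd_w}$ gives the gap of $G_n$. For the double copy, fold $G_{n+1}$ onto it, with twice the period in one coordinate. Pulling back a function increases its energy by at most a constant factor, so the Poincaré inequality of $G_{n+1}$ transfers. ∎

## 3. Random paths on transient carpets

In this section $d_s>2$. Call $A\subset V_n$ **sparse** if
$$|A\cap B(x,r)|\le2\cdot3^d\,r^{(1\wedge\alpha)/2}\qquad\text{for all }x\text{ and all }r\ge1.$$
Summing over dyadic annuli gives, for sparse $A$,
$$\sup_x\sum_{y\in A}(1+|x-y|)^{-\alpha}\le C.\tag{3.1}$$
A random set $B$ is **$\varepsilon$-rare** if $\mathbb P(A\subset B)\le\varepsilon^{|A|}$ for every sparse $A$. Subsets of sparse sets are sparse. Hence a union of $j$ sets, each $\varepsilon$-rare, is $j\varepsilon^{1/j}$-rare.

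**Proposition 3.1.** *There is $C_1$ with the following property. Let $B\subset V_n$ be $\varepsilon$-rare and let $x,y\in V_n$. With probability at least $1-C_1\varepsilon$, there is a law on self-avoiding paths from $x$ to $y$ in $V_n\setminus B$ such that two independent samples satisfy*
$$E\,e^{t|\pi\cap\pi'|}\le e^{C_1t},\qquad0\le t\le1/C_1.$$

*Proof.* **One scale.** Let $D$ be the union of two adjacent copies of $G_b$. For each $z\in D$ we construct a random path $\pi_z$ in $D$ from $z$ to a uniform endpoint, such that
$$h(w):=|D|^{-1}\sum_{z}P(w\in\pi_z)\quad\text{satisfies}\quad\|h\|_2\le Cl_F^{-b\alpha/2}.\tag{3.2}$$
For $0\le i\le b$, let $\nu_i$ be uniform on the copy of $G_i$ containing $z$. Let $\nu_{b+1}$ be uniform on $D$. By Corollary 2.2(c), the electrical flow from $\nu_i$ to $\nu_{i+1}$ within the support of $\nu_{i+1}$ has energy at most $Cl_F^{id_w}\|\nu_i-\nu_{i+1}\|_2^2\le Cl_F^{-i\alpha}$.

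This flow is acyclic. It is therefore the mean of a random path with initial law $\nu_i$ and final law $\nu_{i+1}$. The visiting probabilities of that path equal $\nu_i$ plus the inflow, so they have squared $\ell^2$ norm at most $Cl_F^{-i\alpha}$. Concatenate these paths to obtain $\pi_z$.

Stage $i$ can visit a given vertex for only a fraction $Cl_F^{(i-b)d_h}$ of the points $z$. By Cauchy–Schwarz, its contribution to $h$ has squared norm at most $Cl_F^{id_w-bd_h}$. Summing the norms proves (3.2). Fix $b$ large and put $M=m_F^b$.

**Bad blocks.** A *$j$-block* is one of the canonical copies of $G_{bj}$ in $G_n$, for $0\le j\le J=\lfloor n/b\rfloor$. A $0$-block is bad if it belongs to $B$. A $j$-block is bad if at least two of its $M$ subblocks are bad.

A bad $j$-block thus contains a subset of $B$ with $2^j$ points, of which at most $2^i$ lie in any $i$-block. There are at most $M^{2(2^j-1)}$ possible subsets, and all are sparse when $b$ is large. So a $j$-block is bad with probability at most $(M^2\varepsilon)^{2^j}$. Consequently, with probability at least $1-C\varepsilon$:

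- no $J$-block is bad;
- at every level, the blocks containing $x$ or $y$, and their neighbours, have no bad subblock.

We work on this event.

**Refinement.** Start with any self-avoiding path of $J$-blocks from $x$ to $y$. Suppose that we have such a path $Q_0,\dots,Q_r$ of good $j$-blocks. If $r=0$, refine it to any self-avoiding path of subblocks of $Q_0$ from $x$ to $y$.

Otherwise put $D_i=Q_{i-1}\cup Q_i$. Its subblocks form a copy of $D$ with at most two bad vertices. Call a subblock $z$ of $Q_i$ *usable* if, in each of $D_i,D_{i+1}$ that is defined, $\pi_z$ meets a bad vertex with probability at most $1/4$. By (3.2) and Markov's inequality, at least half of the subblocks are usable. The subblocks $z_0\ni x$ and $z_r\ni y$ are usable.

For $0<i<r$, choose $z_i$ independently and uniformly among the usable subblocks of $Q_i$. Independently in each $D_i$, sample $\pi_{z_{i-1}}$ and $\pi_{z_i}$ with a common endpoint, conditioned to avoid bad vertices. The conditioning event has probability at least $1/2$. Concatenate all these paths and erase loops.

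**Intersections.** Let $Z_j$ count the $j$-blocks common to two independent samples. Condition on both paths at level $j$. Set aside the first two and the last two blocks of each path. For any other common block $Q$, let $\xi_Q\le M$ count its subblocks visited by both refinements before loop erasure. Then $E\xi_Q\le C\|h\|_2^2\le1/4$, where $C$ does not depend on $b$.

Classify the blocks $Q$ by their positions modulo $3$ in the two paths. Within each of the nine classes the $\xi_Q$ are independent. For $9Mt\le1$, Hölder's inequality gives
$$E[e^{tZ_{j-1}}\mid\text{level }j]\le e^{8Mt}\prod_Q(Ee^{9t\xi_Q})^{1/9}\le e^{8Mt+tZ_j/2}.$$
Since $Z_J\le M$, iteration yields $Ee^{tZ_0}\le e^{17Mt}$. ∎

**Corollary 3.2.** *There are $\varepsilon>0$ and $k\in\mathbb N$ with the following property. Let $\mathcal F$ be a $\sigma$-field, let $B$ be an $\mathcal F$-measurable $\varepsilon$-rare set, and let*
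$$q=q_0+\sum_{e\in E_n:\,e\cap B=\emptyset}\ \sum_{i=1}^k\mathbf 1_{\sigma_{e,i}}.$$
*Assume that $q_0$ is $\mathcal F$-measurable and that, given $\mathcal F$, the "coins" $\sigma_{e,i}$ are independent uniform endpoints of $e$. Then for $x\ne y$ there is a coupling of two copies, sharing the data $\mathcal F$, such that*
$$\mathbb P(x,y\notin B,\ q-\mathbf 1_x=q'-\mathbf 1_y)\ge3/4.$$

*Proof.* Condition on $\mathcal F$, on the event of Proposition 3.1. Sample $\pi$ and choose one coin uniformly on each of its edges. Let $\sigma^-$ be obtained by setting the chosen coins to the endpoints that come first along $\pi$. Let $\sigma^+$ be obtained by setting them to the other endpoints. Then $q(\sigma^-)-\mathbf 1_x=q(\sigma^+)-\mathbf 1_y$.

Given $\pi$, the density of $\sigma^\pm$ with respect to fair coins is $L_\pi=\prod_{e\in\pi}(2m_e/k)$, where $m_e$ counts the coins at the prescribed endpoint. Independence gives $E[L_\pi L_{\pi'}]\le(1+1/k)^{|\pi\cap\pi'|}$. After averaging over $\pi$, the density therefore has variance at most $e^{C_1/k}-1$. So both $\sigma^\pm$ are within $Ck^{-1/2}$ of fair coins in total variation. Take $k$ large and $\varepsilon$ small. ∎

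We fix these $\varepsilon$ and $k$ in Sections 5 and 6.

## 4. Tools from quantum statistical mechanics

In Sections 4–6 we assume $U<\infty$. All traces converge, since the interaction grows quadratically in the particle number.

### 4.1 World lines

The Feynman–Kac formula [Gi] represents $\Xi$ by families of closed random walk paths winding around the time circle $\mathbb R/\beta\mathbb Z$. A path of duration $t$ carries the factor $e^{\mu t}$. A family carries the factor $e^{-\mathcal U}$, where $\mathcal U$ is $U$ times the total time that pairs of particles spend at a common site. Let $\mathbb P$ be the resulting probability measure, and let $\mathbf n(t)$ be the occupation vector at time $t$. Put
$$\mathsf P_x(\zeta,\xi)=(\zeta_x+1)\,\mathbb P\big(\mathbf n(0)=\zeta+\mathbf 1_x,\ \mathbf n(\beta/2)=\xi\big).$$
The matrix $\Xi^{-1/2}e^{-\beta H/2}$ has nonnegative entries in the occupation basis. Their squares form the law of $(\mathbf n(0),\mathbf n(\beta/2))$. Expanding $\Xi^{-1}\operatorname{Tr}(e^{-\beta H/2}a_x^\dagger a_ye^{-\beta H/2})$ therefore gives
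$$\gamma(x,y)=\sum_{\zeta,\xi}\sqrt{\mathsf P_x\mathsf P_y}\ \ge\ \sum_{\zeta,\xi}\mathsf P_x\wedge\mathsf P_y.\tag{4.1}$$

### 4.2 Kicks and open paths

Let $\delta=\beta/N$ with $N\in\mathbb N$, and let $\tau:V_n\to\mathbb R$. The *kicked system* is defined by
$$T=e^{\tau\cdot\mathbf n/2}e^{-\delta H}e^{\tau\cdot\mathbf n/2},\qquad\Xi_\tau=\operatorname{Tr}T^N.$$
A path $\omega$ now collects an extra factor $e^{\tau(\omega(t))}$ at each $t\in\delta\mathbb Z$, with half the exponent at an endpoint. Let $\tilde p_{s,t}(x,y)$ be the total weight, without interaction, of the paths from $(x,s)$ to $(y,t)$.

A *correlation* is the normalized trace with sinks $a_x$ and sources $a_y^\dagger$ inserted at given times. By [Gi], it is a sum over pairings of sources with sinks, and over open paths $\boldsymbol\omega$ realizing the pairing with arbitrary winding. The summand is the product of the path weights and a factor $\mathcal R(\boldsymbol\omega)$. Here $\Xi_\tau\mathcal R(\boldsymbol\omega)$ is the integral of $e^{-\mathcal U}$ over the closed paths in the presence of $\boldsymbol\omega$. At equal times, a path of duration zero is allowed for the order $aa^\dagger$ but not for $a^\dagger a$.

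The factor $\mathcal R$ is unchanged when paths are cut into pieces. Since the interaction is repulsive,
$$\mathcal R(\emptyset)=1,\qquad\mathcal R(\boldsymbol\omega\cup\boldsymbol\omega')\le\mathcal R(\boldsymbol\omega)\,e^{-\mathcal U(\boldsymbol\omega')}.\tag{4.2}$$
We write $g(x,t;y,s)$ for the correlation of a sink at $(x,t)$ and a source at $(y,s)$. Time reflection gives $g(x,t;y,s)=g(y,-s;x,-t)$.

Write $a(f)=\sum_xf(x)a_x$. Let $\phi\in\mathbb C^{V_n}$ have the Husimi (coherent state) distribution of $T^N/\Xi_\tau$. Its moments are the antinormally ordered expectations. Suppose that sinks $a(f_i)$ sit at one time in $\delta\mathbb Z$ and sources $a^\dagger(f_i')$ at one time in $\delta\mathbb Z$, with $f_i,f_i'\ge0$. Then their correlation is at most
$$\Big(E\prod_i|\phi(f_i)|^2\Big)^{1/2}\Big(E\prod_i|\phi(f_i')|^2\Big)^{1/2}.\tag{4.3}$$
Indeed, Cauchy–Schwarz reduces this to the case $f_i=f_i'$. With $A=\prod a(f_i)$, the function $j\mapsto\operatorname{Tr}(AT^jA^*T^{N-j})$ is convex. So the correlation is at most $\max(\langle AA^*\rangle,\langle A^*A\rangle)=\langle AA^*\rangle$.

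### 4.3 Two inequalities

**Lemma 4.1.** *For sinks $1,2$ and sources $3,4$, the correlations of the kicked system satisfy $g_{12;34}\le g_{1;3}\,g_{2;4}+g_{1;4}\,g_{2;3}$. The same holds with arbitrary nonnegative hopping amplitudes.*

*Proof.* For a large integer $m$, replace the interaction by factors $\prod_x\prod_{i<n_x}(1-i/m)$ inserted at time intervals $1/(Um)$. By Trotter's formula the correlations converge as $m\to\infty$ in each particle number sector. The factor at $x$ is at most $e^{-n_x(n_x-1)/2m}$, so the sum over sectors converges as well.

This factor is the probability that the particles at $x$ choose distinct labels from $\{1,\dots,m\}$. The approximating system is therefore a gas of vertex-disjoint cycles and paths on a finite directed graph with nonnegative weights. Its vertices are the triples (site, time, label), together with one terminal vertex for each source and sink.

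Split each nonterminal vertex into an incoming and an outgoing copy, joined by an edge of weight one. Configurations become perfect matchings of a bipartite graph, with sinks on one side and sources on the other.

We now use the classical switching argument for matchings. Superpose a matching that uses all four terminals and a matching that uses none. The alternating path starting at $1$ ends at $3$ or $4$, by parity. Exchanging the two matchings along this path is a weight-preserving injection into the pairs counted on the right side. ∎

**Lemma 4.2.** *Consider the Gibbs state of*
$$H'=-\sum_{xy\in E_n}J_{xy}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_x\Big(\frac U2n_x(n_x-1)-\mu_xn_x\Big),\qquad0\le J_{xy}\le2.$$
*With $r=\max_x\langle n_x\rangle$, we have*
$$U\langle n_x\rangle\ge\mu_x,\qquad U\langle n_x(n_x-1)\rangle\le(\mu_x^++4d)\,r+\beta^{-1}.$$
*In particular, if $\rho=\mu/U>0$ and $|\mu_x-\mu|\le w$ for all $x$, then*
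$$-w/U\le\langle n_x\rangle-\rho\le1+\big(w+4d+(\beta\rho)^{-1}\big)/U.$$

*Proof.* The isometry that raises $n_x$ by one preserves entropy. By the Gibbs variational principle it cannot lower the mean energy. It changes the diagonal energy by $Un_x-\mu_x$. It does not raise the hopping energy, since the state has nonnegative entries. This proves the first inequality.

The function $t\mapsto g(x,t;x,0)$ is convex on $(0,\beta)$, with boundary values $\langle n_x\rangle+1$ and $\langle n_x\rangle$. Its derivative at $\beta$, which is $\langle a_x^\dagger[H',a_x]\rangle$, is therefore at least $-1/\beta$. Since
$$[H',a_x]=\sum_{y\sim x}J_{xy}a_y+\mu_xa_x-Un_xa_x,\tag{4.4}$$
the second inequality follows. For the last assertion, apply it where $\langle n_x\rangle=r$ and use $\langle n_x^2\rangle\ge r^2$. ∎

## 5. Bose gas at large chemical potential

**Theorem 5.1.** *Let $d_s>2$. There is $\bar\mu\ge1$ with the following property. If $\mu\ge\bar\mu$ and $\rho:=\mu/U\ge\bar\mu(1+U+\beta^{-1})$, then for all $n$ and all $x,y\in V_n$,*
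$$\rho/2\le\gamma(x,x)\le2\rho,\qquad\gamma(x,y)\ge\rho/4.$$

*Proof.* The diagonal bounds follow from Lemma 4.2. We choose a constant $K$ large, and then $\bar\mu$ large. Put
$$\delta=K/\rho,\qquad D=K^{-3}\rho/(1+U).$$
For fixed $K$, the quantities $D$, $UD$, $\delta UD^2$ and $\beta/\delta$ tend to infinity with $\bar\mu$, uniformly in the parameters. We examine the hops during the window $[-\delta,\delta]$. Let $N_x$ count those into or out of $x$. Call $x$ *regular* if $|n_x(-\delta)-\rho|\le2D$ and $N_x\le64dK$.

**Irregular sites.** For $H'$ as in Lemma 4.2, Hölder's inequality for traces and convexity of the pressure give
$$\Xi^{-1}\operatorname{Tr}\big(e^{-2\delta H'}e^{-(\beta-2\delta)H}\big)\le(\Xi'/\Xi)^{2\delta/\beta}\le\exp\big(2\delta\langle H-H'\rangle_{H'}\big).\tag{5.1}$$
Take $H'=H\mp\frac{UD}4\sum_{x\in A}n_x$. Lemma 4.2 gives $|\langle n_x\rangle_{H'}-\rho|\le D/2$. By Chebyshev's inequality, the time average of $\pm(n_x-\rho)$ over the window exceeds $D$ at every $x\in A$ with probability at most $e^{-\delta UD^2|A|/4}$.

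Next take $H'$ with doubled hopping on the edges meeting $A$. Then (5.1) gives $\mathbb E\,2^{\sum_{x\in A}N_x/2}\le e^{16dK|A|}$. So $N_x>64dK$ throughout $A$ with probability at most $e^{-K|A|}$. Thus the irregular sites form a set that is as rare as we please.

**Local weights.** Expand the trace in the occupation basis. The density of the hop times in the window is a product $\prod_xw_x$, where
$$w_x=\exp\Big(-\int_{-\delta}^\delta\mathcal E_x(n_x(t))\,dt\Big)\prod_{\text{hops at }x}\sqrt{n_x(t-)\vee n_x(t+)}$$
and $\mathcal E_x(j)=\frac U2j(j-1)+(\deg x-\mu)j$.

At a regular site we have $|n_x(t)-\rho|\le3D$ however the hops are timed. In this range $|\mathcal E_x(j+1)-\mathcal E_x(j)|\le CUD$. Retiming the hops changes $n_x(t)$ by at most $CK$. It therefore changes $\log w_x$ by at most
$$CK\delta UD+CK^2/\rho\le C/K.\tag{5.2}$$

**Edges with few hops.** Call an edge $xy$ *poor* if its endpoints are regular and it carries fewer than $k$ hops. Insert a hop from $x$ to $y$ and a later hop back. By the estimates used for (5.2), this multiplies the weight by at least $\rho^2/8$. The two times range over a set of area $2\delta^2$. Each resulting configuration arises in at most $(k+1)^2$ ways.

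Insertions on vertex-disjoint edges affect different factors $w_x$. So $j$ given disjoint edges are all poor with probability at most $(4(k+1)^2/K^2)^j$. As degrees are bounded, the endpoints of poor edges form a set that is as rare as we please.

**Coins.** Condition on the history outside the window and on the number of hops along each directed edge. This determines the regular sites and the poor edges. After a random numbering of the hops, their times have density proportional to $\prod w_x$ with respect to independent uniform variables.

For regular $x$, let $\underline w_x$ be the infimum of $w_x$ over all timings. Given the times, mark each regular $x$ independently with probability $1-\underline w_x/w_x\le C/K$. Let $B$ consist of the irregular sites, the marked sites and the endpoints of poor edges. It is $\varepsilon$-rare.

Condition further on the marks, and on all hop times except those of $k$ hops on each edge disjoint from $B$. Call the resulting $\sigma$-field $\mathcal F$. An unmarked regular site contributes the constant factor $\underline w_x$, so the remaining times are independent and uniform. The sign of each time decides at which endpoint a particle is counted at time $0$.

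Thus $q=\mathbf n(0)$ satisfies the hypothesis of Corollary 3.2, and $\mathbf n(\beta/2)$ is $\mathcal F$-measurable. Since $n_x(0)\ge\rho/2$ outside $B$, formula (4.1) gives $\gamma(x,y)\ge\frac34\cdot\frac\rho2$. ∎

## 6. Bose gas at bounded chemical potential

In this section $d_s>2$, $\beta\ge1$ and $0<\mu\le\bar\mu$. We put
$$u=U\wedge1,\qquad\rho=\mu/u.$$

**Theorem 6.1.** *There is $C_2$ such that, if $\rho\,v(\beta\wedge\mu^{-1})\ge C_2$ and $n\ge n_0(\mu)$, then $c\rho\le\gamma(x,x)\le C\rho$ for all $x$, and $\rho_n^0\ge c\rho$.*

Let $\eta$ be a small constant. Put $\delta=\beta/N$, where $N=\lceil8\vee(\beta\mu/\eta)\rceil$. Then $\mu\delta\le\eta$ and $\delta\ge c\eta(\beta\wedge\mu^{-1})$. Let $\ell$ be the largest power of $l_F$ not exceeding $\ell(\delta)$. Partition $V_n$ into *cells* $Q$ of side $\ell$. They have a common cardinality $|Q|\asymp v(\delta)$, and they form a smaller carpet graph.

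We choose $\eta$ after the other auxiliary constants, and $C_2$ last. Thus $\rho|Q|$ is as large as we please. If $U>1$, then $\rho=\mu\le\bar\mu$, which forces $\delta\ge1$ and $\rho\le\eta$. The heat kernel will be used only at times at most $C/\mu$, and this determines $n_0(\mu)$.

### 6.1 Density bounds

Let $\kappa$ be a small constant. Call $\tau$ **admissible** if
$$\|\tau\|_\infty\le\kappa,\qquad\sup_x\sum_y|\tau(y)|\,(1+|x-y|/\ell)^{-\alpha}\le\kappa\,(\delta\wedge1)\,|Q|.$$
Summing Corollary 2.2(a) over the kick times shows that $E\sum_j|\tau(X_{j\delta})|\le C\kappa$, from any starting point and time. It follows that
$$E\,e^{2\sum_j|\tau(X_{j\delta})|}\le1+C\kappa,\qquad\big|e^{-\mu(t-s)}\tilde p_{s,t}-p_{t-s}\big|\le\frac{C\kappa}{v(t-s)}.\tag{6.1}$$
To see this, expand the product over the kicks. The terms of order $j$ have total mass at most $(C\kappa)^j$. For the kernel estimate, one of the $j+1$ time gaps has length at least $(t-s)/(j+1)$. Bound its kernel uniformly, and sum the other gaps from the two ends. The same proof applies to a killed walk, and to a walk run at any speed in $[1/2,1]$.

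**Proposition 6.2.** *Let $\tau$ be admissible. In any $g(x,t;y,s)$, the paths of duration at least $1/\mu$ contribute at most $C\rho$. Moreover $\langle a_x^\dagger a_y\rangle\le C\rho$ at every time.*

*Proof.* Let $s_1\le1/4$ be a small constant, and choose $s\in\delta\mathbb N$ with $s_1/2\le\mu s\le s_1$. The constants in the first two steps do not depend on $s_1$.

**Two walks.** Start independent walks $\omega,\omega'$ at one site at time $-s$. Let $I$ be their collision time after $[0,s]$ is wrapped around the circle:
$$I=\sum_{j\in\mathbb Z}\int\mathbf 1\{t,\,t+j\beta\in[0,s],\ \omega(t)=\omega'(t+j\beta)\}\,dt.$$
Put $F(\omega,\omega')=1-e^{-uI}$ and $p=us(1+s/\beta)/v(s)$. Since $us\le1/\rho$, the number $p\le2/(\rho v(\delta))$ is small. Corollary 2.2(a) gives $E[uI\mid\omega']\le Cp$ and $E[uI]\ge cp$.

Consider collisions at two parameters $(t,j)$ and $(t',j')$. Their joint probability is at most $C/[v(s)\,v(|t-t'|\vee|j-j'|\beta)]$, in whichever order the second walk meets them. Now $\int_0^\infty dt/v(t)<\infty$ and $\sum_{j\ge1}1/v(j\beta)\le C/v(\beta)$. Hence
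$$E(uI)^2\le Cp\,u\,(1+s/v(\beta))\le Cp.$$
Using $F\ge\theta uI-(\theta uI)^2$ with a small constant $\theta$, we conclude that
$$EF\ge cp,\qquad E[F\mid\omega']\le Cp.$$

**Many walks.** For $m$ independent walks of this kind, put $\Pi_m=\prod_{i<j\le m}(1-F_{ij})$ and $q_m=E\Pi_m$. Let $M=2\lfloor c_1/p\rfloor$ with $c_1$ small. For $m\le M$ we have $q_{m+1}\ge(1-Cmp)q_m\ge q_m/2$. Bonferroni's inequality gives
$$q_{m+1}\le q_m-mE[F_{1,m+1}\Pi_m]+\tbinom m2E[F_{1,m+1}F_{2,m+1}\Pi_m].$$
The last expectation is at most $Cp^2q_{m-2}$. The preceding one is at least $(cp-Cmp^2)q_{m-1}$, since $\prod_i(1-F_{1i})\ge1-\sum_iF_{1i}$. Thus $q_{m+1}\le(1-cmp+Cm^2p^2)q_m$. Applying this for $M/2\le m<M$, we find $c_2>0$ such that
$$q_m\le e^{-c_2(m-M/2)},\qquad0\le m\le M.\tag{6.2}$$

**A closed inequality for a high moment.** Put $f_x=\tilde p_{0,s}(x,\cdot)$ and
$$Y=\max_x\big(E|\phi(f_x)|^{2M}\big)^{1/M}<\infty.$$
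Let $f$ be a maximizing $f_x$. Expand $Y^M=\langle a(f)^Ma^\dagger(f)^M\rangle$ in $M$ open paths. All $M!$ pairings contribute equally.

Call a path *short* if its duration is less than $3s$. By (6.1), the short paths from $f$ to $f$ have total weight $S\le C(1+s/\beta)/v(s)$. In particular $MS\le C/(us)$.

Suppose that exactly $m$ paths are not short. From each of them cut off two initial pieces and one final piece, each of duration $s$. Use (4.2) to discard all interactions of these pieces and of the short paths, except those among the $m$ first pieces.

The first pieces, weighted by $f$, are the second halves of kicked walks started at one site at time $-s$. By Cauchy–Schwarz and (6.1), they contribute at most $e^{(2\mu s+C\kappa)m}q_m^{1/2}$.

Fix their endpoints $w_i$. The second pieces then form sources $a^\dagger(f_{w_i})$, and the final pieces form sinks $\sum_zf(z)a(f_z)$. The remaining middle parts, summed over their $m!$ pairings, give the correlation of these sources and sinks. By (4.3) and Hölder's inequality it is at most $(\|f\|_1Y)^m$.

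Using $M!/m!\le M^{M-m}$ and (6.2), we obtain
$$Y^M\le\sum_m\binom Mm(MS)^{M-m}\big(e^{3s_1+C\kappa}Y\big)^mq_m^{1/2}\le e^{c_2M/4}\big(MS+e^{3s_1+C\kappa-c_2/2}\,Y\big)^M.$$
Fix $s_1$, and take $\kappa$ small, so that $3s_1+C\kappa\le c_2/8$. Taking $M$th roots gives $Y\le CMS\le C\rho$.

Finally, consider the paths of duration at least $4s$ in any $g$. Cut off both ends at times in $\delta\mathbb Z$, removing pieces of duration between $s$ and $s+\delta$. By (4.2) and (4.3), these paths contribute at most $CY$. The shorter paths contribute at most $C\sum_{j\ge1}1/v(j\beta)\le C\rho$ to $\langle a_x^\dagger a_y\rangle$. ∎

**Proposition 6.3.** *If $\tau$ is admissible, then $\langle n_x\rangle\ge c\rho$ at time $0$, for every $x$.*

*Proof.* **A differential inequality.** Let $m(x,t)$ be the maximum of $\langle a_x^\dagger a_y\rangle$ at time $t$, over $y=x$ and $y\sim x$. We know that $m\le C\rho$. Put $b_x=a_x$ if $U\le1$, and $b_x=\mathbf 1_{\{n_x=0\}}a_x$ if $U>1$. In the second case the following hold entrywise in the occupation basis:
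$$b_x\le a_x\le b_x+n_xa_x,\qquad[H,b_x]\ge\sum_{y\sim x}(b_y-b_x-2n_xa_y)+\mu b_x.$$
Indeed, $b_x$ commutes with the interaction, $[b_x,a_x]\ge0$, and $[b_x,a_x^\dagger]=\mathbf 1_{\{n_x=0\}}-\mathbf 1_{\{n_x=1\}}\ge1-2n_x$.

Fix a source, and let $\psi(x,t)$ be its correlation with $b_x$ at time $t$. Apply Lemma 4.1 to the cubic terms above, or to the cubic term in (4.4) if $U\le1$. Recall that $\rho\le\eta$ when $U>1$. We find that $\psi\le g\le2\psi$. Moreover, for any constant $\bar m\le C\rho$, wherever $m\le\bar m$ we have between kicks
$$\partial_t\psi\ge\theta\Delta\psi+(\mu-16d\,u\bar m)\psi.\tag{6.3}$$
Here $\theta=1$ if $U\le1$, and $\theta=1-4\bar m\ge1/2$ otherwise. A kick multiplies $\psi$ by $e^\tau$. At the time of the source $\psi$ can only jump upwards, since $\langle[b_x,a_x^\dagger]\rangle\ge0$. Thus $\psi$ is a positive periodic supersolution for all real $t$.

**The density is large somewhere near $x$.** Let $t_1=\Lambda/\mu$ with $\Lambda\ge\bar\mu$. Let $B'=B(x,\ell(t_1))$, and let $B$ be the concentric ball enlarged by a constant factor as in Corollary 2.2(b). Suppose that $m\le\rho/(32d)$ on $B$ at all times between kicks. Then (6.3) and (6.1), applied to the walk killed outside $B$, give
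$$\min_{B'}\psi(\cdot,t+t_1)\ge c\,e^{\Lambda/2}\min_{B'}\psi(\cdot,t),$$
with $c$ independent of $\Lambda$. For a large fixed $\Lambda$ this contradicts the boundedness of $\psi$. As $m$ has period $\delta$, it follows that $m(z,t)>\rho/(32d)$ for some $z\in B$ and $t\in(0,\delta)$.

**Propagation to $x$.** In the correlation realizing $m(z,t)$, the paths of duration at most $5t_1$ contribute at most $C/v(\beta)$. This is negligible compared with $\rho$. Choose $t_2\in[t_1,2t_1]$ with $2t_2\notin\delta\mathbb Z$. Cut the other paths at time $t_2$ near their beginning and at time $-t_2$ near their end.

Proposition 6.2 bounds the middle parts by $C\rho$. By (6.1) and the exit bound, we may therefore restrict both cut points to a ball $B''=B(x,C\ell(t_1))$, losing at most half of the contribution. The kernels of the end pieces are at most $C/v(t_1)$. Consequently
$$\sum_{w,w'\in B''}g(w',-t_2;w,t_2)\ge c\rho\,v(t_1)^2.$$
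On the other hand, apply (6.3) with $\bar m=C\rho$. If $\kappa$ is small enough, (6.1) gives, for every source,
$$g(x,0-;\,\cdot\,)\ge\frac c{v(t_1)}\sum_{w'\in B''}g(w',-t_2;\,\cdot\,).$$
Use this once for the sink and, by time reflection, once for the source. The result is $\langle n_x\rangle\ge c\rho$. ∎

We now fix $\kappa$. The case $\tau=0$ gives the diagonal bounds of Theorem 6.1.

**Corollary 6.4.** *There is $c_3>0$ such that, in the system without kicks and for admissible $\tau\ge0$,*
$$\mathbb E\,e^{\tau\cdot\mathbf n(0)}\le e^{C\rho\|\tau\|_1},\qquad\mathbb E\,e^{-\tau\cdot\mathbf n(0)}\le e^{-4c_3\rho\|\tau\|_1}.$$

*Proof.* For either sign of $\tau$, Hölder's inequality for traces gives $\mathbb Ee^{\tau\cdot\mathbf n(0)}\le(\Xi_\tau/\Xi)^{1/N}$. Convexity of $\theta\mapsto\log\Xi_{\theta\tau}$ bounds this by $\exp\sum_x\tau(x)\langle n_x\rangle_\tau$. Apply Propositions 6.2 and 6.3. ∎

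### 6.2 Comparison with a Poisson process

From now on there are no kicks. Consider the point process of particle trajectories during $[-\delta,\delta]$. Let $W$ be the measure on such trajectories given by the walk started from counting measure. Let $Q^R$ be the set of sites within distance $R\ell$ of $Q$, and put
$$\|\omega\|=1+\frac{\operatorname{diam}\omega}\ell+\frac{\#\{\text{jumps of }\omega\}}{1\vee\delta}.$$
The exit bound and the Poisson tail of the number of jumps give
$$W(\omega\text{ meets }Q^R,\ \|\omega\|>r)\le C_R\,|Q|\,e^{-cr}.\tag{6.4}$$

**Lemma 6.5.** *Let $R\ge1$ and let $A$ be a sparse set of cells. For $Q\in A$, let $Y_Q$ be a sum, over tuples of at most four distinct trajectories meeting $Q^R$, of a nonnegative function of the tuple. Then $\mathbb E\prod_{Q\in A}Y_Q$ is at most the same expectation for the Poisson process of intensity*
$$C\rho\,(R+\operatorname{diam}\omega/\ell)^\alpha\,W(d\omega).$$
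*The constant $C$ does not depend on $R$. The statement remains true if the trajectories are labelled independently.*

*Proof.* Expand the product according to coincidences among the trajectories. It suffices to bound the factorial moment density with respect to $W^{\otimes m}$ at trajectories $\omega_i$ meeting $Q_i^R$, where each cell of $A$ occurs at most four times among $Q_1,\dots,Q_m$.

Let $x_i,y_i$ be the endpoints of $\omega_i$. Follow these particles during $[-2\delta,2\delta]$ and discard their interactions there. By (4.2) and (4.3), the density is at most
$$e^{4\mu\delta m}\Big(E\prod_i|\phi(f_i)|^2\Big)^{1/2}\Big(E\prod_i|\phi(f_i')|^2\Big)^{1/2},\qquad f_i=p_\delta(x_i,\cdot),\quad f_i'=p_\delta(y_i,\cdot).$$
Put
$$t_i=\rho^{-1}(R+\operatorname{diam}\omega_i/\ell)^{-\alpha},\qquad\tau=\sum_it_if_i,\qquad\mathsf B=\sum_it_i|f_i\rangle\langle f_i|.$$
For every $x$ we have $t_i(1+|x-x_i|/\ell)^{-\alpha}\le C\rho^{-1}(1+\operatorname{dist}(x,Q_i)/\ell)^{-\alpha}$. By (3.1) and Corollary 2.2(a), the two quantities in the definition of admissibility are at most $C/(\rho|Q|)$ and $C/\rho$. Hence $2\tau$ is admissible.

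Each $f_i$ is a probability vector, so $0\le\mathsf B\le\tau$ as operators. Also $\operatorname{tr}\mathsf B\le Cm/(\rho|Q|)$. Write $\Gamma(O)=\bigoplus_jO^{\otimes j}$, which is monotone on positive operators. Diagonalizing $\mathsf B$ and using Corollary 6.4, we get
$$E\prod_it_i|\phi(f_i)|^2\le Ee^{\langle\phi,\mathsf B\phi\rangle}=\frac{\langle\Gamma((1-\mathsf B)^{-1})\rangle}{\det(1-\mathsf B)}\le e^{2\operatorname{tr}\mathsf B}\,\mathbb Ee^{2\tau\cdot\mathbf n(0)}\le C^m.$$
The same holds for the $f_i'$. So the density is at most $\prod_i(C/t_i)$, as required. ∎

### 6.3 Proof of Theorem 6.1

We choose constants $R_0,R,K,K'$ large, in this order and before $\eta$.

**Mobile particles.** For each pair $e=\{Q,Q'\}$ of adjacent cells, define a law $\nu_e$ on trajectories as follows. Choose $\omega(-\delta)$ and $\omega(\delta)$ uniformly in $Q^{R_0}\cup Q'^{R_0}$, and $\omega(0)$ uniformly in $Q\cup Q'$, all independently. Join these points by bridges conditioned to stay in $Q^R\cap Q'^R$. For large $R$, Corollary 2.2 gives
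$$\frac c{|Q|}\le\frac{d\nu_e}{dW}\le\frac{C'}{|Q|}\quad\text{on the support of }\nu_e.\tag{6.5}$$
Only $C'$ may depend on $\eta$, and only when $\delta<1$.

Independently give each trajectory at most one label, choosing $e$ with probability $(K/\rho)\,d\nu_e/dW$. This is possible because $\rho|Q|$ is large. Call the labelled particles *mobile*.

Number the particles at random. Let $\mathcal F_0$ record the history outside the window, all endpoints and labels, and all non-mobile trajectories. Given $\mathcal F_0$, the law of the mobile trajectories is the product of the conditional laws $\nu_{e_i}(\,\cdot\mid\text{endpoints})$, reweighted by $e^{-\mathcal U}$. We realize it with the following variables.

- Each mobile particle $i$ has a fair *coin* $\sigma_i$, which selects one of the two cells in its label $e_i$.
- Each cell $Q$ has a list of *slots*, one for each mobile particle whose label contains $Q$. The slots have independent uniform positions in $Q$.
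- For each mobile $i$ and each slot in a cell of $e_i$ there is a *candidate* trajectory. It is sampled independently from $\nu_{e_i}$, given the endpoints of $i$ and with $\omega(0)$ at the position of the slot.
- Each pair of particles has an independent standard exponential *threshold*.

The particles with $\sigma_i=Q$ take the first slots of $Q$, in the order of their numbers, and follow the corresponding candidates.

Let $I(\omega,\omega')$ now denote the collision time within the window. Two possible trajectories of different particles *clash* if $UI$ exceeds the threshold of that pair of particles. Conditioning on the absence of clashes among the trajectories actually followed produces the weight $e^{-\mathcal U}$. We have thus extended $\mathbb P$ to all the variables above.

**Bad cells.** A cell $Q$ belongs to $B$ if one of the following holds.

- (B1) Some $e\ni Q$ is the label of fewer than $k$ particles.
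- (B2) More than $K'$ particles have a label containing a cell within distance $2R\ell$ of $Q$.
- (B3) A candidate for a slot of $Q$ clashes with a non-mobile trajectory, or with a candidate for a different particle and a different slot.

We show that $B$ is $\varepsilon$-rare. Let $A$ be a sparse set of cells.

*Condition (B1).* By (3.1), the function equal to $c\kappa(\delta\wedge1)$ on the cells of $A$ and zero elsewhere is admissible. So Corollary 6.4 shows that the cells with fewer than $2c_3\rho|Q|$ particles at time $0$ are as rare as we please when $C_2$ is large.

Next consider the cells in which more than $c_3\rho|Q|$ of these particles have trajectories of diameter above $R_0\ell$. By Lemma 6.5, (6.4) and Markov's inequality, they are $Ce^{-cR_0}$-rare.

In any other cell, at least $c_3\rho|Q|$ trajectories with $\omega(0)\in Q$ lie in the support of every $\nu_e$ with $e\ni Q$. By (6.5), the expected number of them that receive a given label is at least $cK$. The labels are independent, and different cells use different trajectories. So (B1) is as rare as we please for large $K$.

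*Condition (B2).* We use Lemma 6.5 with $4R$ in place of $R$. In its Poisson process the trajectories labelled $e$ have intensity at most $CK\nu_e$. Pass to a subset of $A$ of size at least $c|A|$ whose cells are $20R\ell$ apart. For these cells the Poisson counts in (B2) are independent and have bounded means. Markov's inequality makes (B2) as rare as we please for large $K'$.

*Condition (B3) without (B2).* Again assume that $A$ is $20R\ell$-separated. Condition on the actual labelled trajectories. The unused slots and candidates keep their original conditional laws. The thresholds are independent and stochastically larger than standard exponentials. So the events in question are conditionally independent over $Q\in A$, and two given trajectories clash with probability at most $1\wedge UI$.

Each slot is either unused or is the time-zero position of a mobile particle, which we call its owner. When (B2) fails, every relevant cell has at most $K'$ slots. A union bound therefore bounds the conditional probability by a variable $Y_Q$ as in Lemma 6.5. Namely, we sum the conditional mean of $1\wedge UI$ over the two particles, the cells of their slots and the owners of those slots, with a factor $K'$ for each unused slot.

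For every fixed trajectory $\omega'$,
$$\int\big(1\wedge UI(\omega,\omega')\big)\,\nu_e(d\omega)\le\frac{Cu\delta}{|Q|}\,\|\omega'\|,\tag{6.6}$$
with $C$ independent of $\eta$. If $U\le1$, this holds without the factor $\|\omega'\|$, because the one-time marginals of $\nu_e$ are at most $C/|Q|$. That bound is trivial for $\delta<1$, and follows from (6.5) otherwise. If $U>1$, then $\delta\ge1$. A first meeting occurs at time $-\delta$ or at a jump of one of the two paths. Hence $W(I>0)\le1+\#\{\text{jumps of }\omega'\}+4d\delta$, and (6.5) applies.

Now evaluate $\prod Y_Q$ in the Poisson process, with the intensity of label $e$ increased to $CK\nu_e$. Under $\nu_e$ the time-zero position is independent of the endpoints. The two trajectories in (B3) belong to different particles and different slots, so they are independent in every term of $Y_Q$. Each candidate has law at most $2\nu_e$, where $e$ is the label of its particle.

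Given the non-mobile trajectories, the $Y_Q$ are independent. By (6.4)–(6.6), their conditional means are at most
$$\frac{Cu\delta}{|Q|}\Big(1+\sum_{\omega\text{ meets }Q^R}\|\omega\|\Big)\le C\mu\delta\prod_{\omega\text{ meets }Q^R}\Big(1+\frac{\|\omega\|}{\rho|Q|}\Big),$$
where $\omega$ runs over the non-mobile trajectories. By sparsity, one trajectory meets $j\le C\|\omega\|^{1/2}$ of the sets $Q^R$ with $Q\in A$. For such $j$,
$$\Big(1+\frac{\|\omega\|}{\rho|Q|}\Big)^j-1\le\frac{(1+\|\omega\|)^{C\|\omega\|^{1/2}}}{\rho|Q|}\,\mathbf 1_{\{j\ge1\}}.$$
By (6.4), the right side has integral at most $C|A|$ against the Poisson intensity. The exponential formula for Poisson processes now gives
$$\mathbb E\prod_{Q\in A}Y_Q\le(C\eta)^{|A|}.\tag{6.7}$$
For small $\eta$, this completes the proof that $B$ is $\varepsilon$-rare.

**Coins.** Let $\mathcal F$ record $\mathcal F_0$, all slots, candidates and thresholds, and all coins except $k$ for each label disjoint from $B$. The set $B$ is $\mathcal F$-measurable, since it does not depend on the coins.

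Changing the unrecorded coins changes the assignment of slots only in cells outside $B$. It can neither create nor remove a clash. So these coins are independent and fair given $\mathcal F$. Corollary 3.2 therefore applies, on the graph of cells, to the vector $q$ counting the mobile particles in each cell at time $0$.

Fix cells $Q_1\ne Q_2$ and take the resulting coupling. With probability at least $3/4$ we have $q-\mathbf 1_{Q_1}=q'-\mathbf 1_{Q_2}$. On this event, tag the particle in the last used slot of $Q_1$ in the first copy, and the particle in the last used slot of $Q_2$ in the second. After removal of the tagged particles, the two configurations at time $0$ coincide. The two copies also share $\mathbf n(\beta/2)$.

**From cells to sites.** Fix $x\in Q_1$ and $y\in Q_2$. In the first copy, resample the tagged trajectory from $\nu_e$, where $e$ is its label, with the same endpoints and with $\omega(0)=x$. Accept the result with probability $\exp(-U\sum_jI(\omega,\omega_j))$, where $j$ runs over the other particles. Do the same with $y$ in the second copy. Let $\mathcal A_{xy}$ be the event that the coupling succeeds and both trajectories are accepted.

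Averaged over $x$, the new trajectory is a candidate for an unused slot. A union bound over the possible tagged particles, estimated as in (6.7) with $|A|=1$, bounds the average rejection probability by $C\eta$. So the average of $\mathbb P(\mathcal A_{xy})$ over $x$ and $y$ is at least $1/2$.

Consider the law of the accepted configuration in the first copy. To bound it, sum over all choices of a tagged mobile particle in $Q_1$, drop the interaction of its old trajectory, and integrate that trajectory out. The integration gives a factor $1/2$, and the acceptance probability restores the interaction of the new trajectory. Under $\nu_e$, the event $\omega(0)=x$ has conditional probability $1/(2|Q|)$. So the accepted law is at most $|Q|$ times the measure obtained from $\mathbb P$ by summing over a tagged mobile particle at $(x,0)$.

A particle is mobile with probability at most $C/(\rho|Q|)$, where $C$ may now depend on $\eta$. Hence, on $\mathcal A_{xy}$, the joint law of the untagged configuration at time $0$ and of $\mathbf n(\beta/2)$ is at most $C\rho^{-1}\mathsf P_x$. Viewed in the second copy, the same law is at most $C\rho^{-1}\mathsf P_y$. By (4.1),
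$$\gamma(x,y)\ge c\rho\,\mathbb P(\mathcal A_{xy}).$$
Averaging over sites and over pairs of cells gives $\rho_n^0\ge c\rho$. ∎

## 7. Critical density and connection to random walk

*Proof of Theorem 1.2.* (i) Put $z=e^{\beta\mu}$ and let $n$ be large. For $z\le1/2$, discarding the interaction gives
$$\sum_y\gamma(x,y)\le\sum_{j\ge1}z^j\le1,\qquad\log\Xi(z)\le Cz|V_n|/v(\beta).$$
Choose $c|V_n|/v(\beta)$ disjoint balls of radius $C\ell(\beta)$. By Corollary 2.2(b), the closed paths of duration $\beta$ inside each ball have total weight at least $cz$. Allowing at most one such path per ball gives $\log\Xi(1/2)\ge c|V_n|/v(\beta)$, for every $U\le\infty$.

The function $\log\Xi$ is convex in $\log z$. Comparing $z=1/2$ with a small fixed $z$ shows that the mean density at $z=1/2$ is at least $c/v(\beta)$. For smaller densities we thus have $z\le1/2$, and so $\rho_n^0\le1/|V_n|$.

(ii) The bounds of Theorem 6.1 are uniform in $U\ge1$. They extend to $U=\infty$ by taking the limit at fixed $n,\beta,\mu$.

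Choose $C_3$ so that both Theorems 5.1 and 6.1 give $\rho/C_3\le\gamma(x,x)\le C_3\rho$. The mean density increases with $\mu$. It is therefore enough to check that one of the two theorems applies for each $\rho\in[\rho_{\rm tot}/C_3,\,C_3\rho_{\rm tot}]$, since $\mu_n$ then lies in the corresponding interval. In all cases $\rho v(\beta)\ge C_*/C_3$ is large.

Suppose that $\rho_{\rm tot}\le c_*$, and take $\mu=(U\wedge1)\rho$. Then $\rho v(1/\mu)\ge\rho^{1-d_s/2}$ is large, and Theorem 6.1 applies.

Suppose instead that $U\le c_*\rho_{\rm tot}$, and take $\mu=U\rho$. Then $\mu\le C_3c_*\rho^2$ and $U^2\le C_3c_*\mu$. If $\mu\ge\bar\mu$, both $\rho$ and $\rho/U$ are large, and Theorem 5.1 applies. If $\mu\le\bar\mu$, then $U\le1$ and $\rho v(1/\mu)\ge\rho\mu^{-1/2}\ge(C_3c_*)^{-1/2}$, so Theorem 6.1 applies. ∎

*Proof of Theorem 1.1.* Statements 1 and 2 are equivalent by Theorem 2.1. Statement 1 implies 3 by Theorem 5.1 and the monotonicity of the density in $\mu$. It implies 4 by Theorem 1.2. Each of 3 and 4 implies 5.

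It remains to exclude BEC when $d_s\le2$, which we do by the Mermin–Wagner argument. Here constants may depend on $\beta,U,\rho_{\rm tot}$. By Lemma 4.2, $\mu_n$ is bounded above, and then $\langle n_x^2\rangle\le C$ uniformly in $n$ and $x$. For $U=\infty$ the last bound is trivial.

Apply Bogoliubov's inequality
$$|\langle[O,A]\rangle|^2\le\tfrac\beta2\langle AA^*+A^*A\rangle\,\langle[O,[H,O]]\rangle$$
to $A=a_x^\dagger a_y$ and $O=\sum_zf(z)n_z$. This gives
$$\gamma(x,y)^2(f(x)-f(y))^2\le C\sum_{zw\in E_n}(f(z)-f(w))^2.$$
Optimizing over $f$ yields $\gamma(x,y)^2\le C/R_{\rm eff}(x,y)$, where
$$R_{\rm eff}(x,y)=\int_0^\infty\big(p_t(x,x)+p_t(y,y)-2p_t(x,y)\big)\,dt.$$
The integrand is nonnegative, and $\int_0^\infty dt/v(t)=\infty$. By Corollary 2.2(a), $R_{\rm eff}(x,y)\to\infty$ as $|x-y|\to\infty$, uniformly in $n$. Hence $\rho_n^0\to0$. ∎

The next result shows that some restriction on the coupling is necessary in Theorem 1.2(ii).

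**Proposition 7.1.** *There is $C_4$ with the following property. Let $m\ge1$ be an integer, let $U\ge C_4m$ be finite, and let $\mu=(m-\frac12)U$. Then for every $\beta\ge1$ the mean density lies in $[m-\frac34,m+1]$, and $\rho^0_n\to0$.*

*Proof.* The density bounds follow from Lemma 4.2. Multiply the off-diagonal part of $H$ by $J\in[0,1]$, and put
$$\chi(J)=\max_x\sum_y\int_0^\beta g(x,t;y,0)\,dt.$$
Differentiating in $J$ and using Lemma 4.1 gives $\chi'\le2d\chi^2$ almost everywhere.

At $J=0$ the sites decouple, and $|\mathcal E_x(j+1)-\mathcal E_x(j)|\ge U/4$ for all $j$. Therefore $\chi(0)\le4\max_x(2\langle n_x\rangle+1)/U\le Cm/U$. For large $C_4$ we conclude that $\chi(1)\le1$.

By (4.4), the function $\Phi(t)=\sum_{x,y}g(x,t;y,0)$ satisfies $\Phi'\le\mu\Phi$ when $J=1$. Thus
$$\sum_{x,y}\gamma(x,y)=\Phi(\beta-)\le\frac{\mu}{1-e^{-\beta\mu}}\int_0^\beta\Phi(t)\,dt\le\frac{\mu|V_n|}{1-e^{-\beta\mu}}.\qquad∎$$

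## 8. The XY model and open problems

The classical XY model of [Ch, Section 8] has spins $\mathbf S_x$ on the unit sphere of $\mathbb R^3$, with energy $-\sum_{xy\in E_n}(S_x^1S_y^1+S_x^2S_y^2)$. The second problem posed there asks whether transience implies long-range order.

**Theorem 8.1.** *If $d_s>2$ and $\beta$ is large enough, then $\langle S_x^1S_y^1+S_x^2S_y^2\rangle\ge c$ for all $n$ and all $x,y\in V_n$.*

*Proof.* Write $S^1_x+iS^2_x=r_xe^{i\theta_x}$. Given $r$, the angles form a plane rotor model with couplings $\beta r_zr_w$. Its two-point function is nonnegative, and its partition function increases in each $r_z$. So, given the other radii, $r_z\le r_0$ has probability at most its a priori value, which is at most $r_0^2$. Thus $B=\{z:r_z\le r_0\}$ is $r_0^2$-rare. Fix $r_0$ so that the event of Proposition 3.1 has probability at least $1/2$, and fix $r$ in that event.

We follow the argument of Garban and Spencer [GS]. Let $\vartheta_z$ be independent uniform angles. On each edge, observe $\omega_{zw}=\vartheta_z-\vartheta_w+\xi_{zw}$. The errors $\xi_{zw}=-\xi_{wz}$ are independent, with densities proportional to $e^{\beta r_zr_w\cos\xi}$. Put $\lambda_e=Ee^{i\xi_e}$ and
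$$Z=E_\pi\prod_{e\in\pi}\lambda_e^{-1}e^{i\omega_e}.$$
Then $E[\bar Ze^{i(\vartheta_x-\vartheta_y)}]=1$. On edges disjoint from $B$ we have $\lambda_e\ge\lambda$, where $\lambda\to1$ as $\beta\to\infty$. So for large $\beta$, Proposition 3.1 gives $E|Z|^2\le E\lambda^{-2|\pi\cap\pi'|}\le4$.

Given $\omega$, the law of $\vartheta$ is the rotor model with phase shifts $\omega$ on the edges. The inequality of Messager, Miracle-Solé and Pfister [MMP] states that the two-point function of this model is bounded in modulus by the one without shifts. Hence
$$1\le\langle\cos(\theta_x-\theta_y)\rangle_r\,E|Z|\le2\langle\cos(\theta_x-\theta_y)\rangle_r.$$
Since $x,y\notin B$, averaging over $r$ gives the lower bound $r_0^2/4$. ∎

Two questions remain open.

**Problem 8.2 ([Ch]).** Does the hardcore gas at half filling, in the form of the spin-$\frac12$ XY model, condense on every transient GSC graph? Both of our constructions of coins need a small parameter, and this model has none.

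**Problem 8.3.** At fixed $\beta$, does the critical density converge to that of the ideal gas as $U\to0$? Theorem 1.2 locates it only up to constant factors.

## References

[ALSSY] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, Bose–Einstein quantum phase transition in an optical lattice model, *Phys. Rev. A* 70 (2004), 023612.

[AMMSS] E. Abbe, L. Massoulié, A. Montanari, A. Sly, N. Srivastava, Group synchronization on grids, *Math. Stat. Learn.* 1 (2018).

[BB1] M. T. Barlow, R. F. Bass, Random walks on graphical Sierpinski carpets, in *Random Walks and Discrete Potential Theory*, Cambridge Univ. Press, 1999.

[BB2] M. T. Barlow, R. F. Bass, Stability of parabolic Harnack inequalities, *Trans. Amer. Math. Soc.* 356 (2004).

[BBKT] M. T. Barlow, R. F. Bass, T. Kumagai, A. Teplyaev, Uniqueness of Brownian motion on Sierpinski carpets, *J. Eur. Math. Soc.* 12 (2010).

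[BPP] I. Benjamini, R. Pemantle, Y. Peres, Unpredictable paths and percolation, *Ann. Probab.* 26 (1998).

[Ch] J. P. Chen, Statistical mechanics of Bose gas in Sierpinski carpets, arXiv:1202.1274.

[DLS] F. J. Dyson, E. H. Lieb, B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, *J. Stat. Phys.* 18 (1978).

[Gi] J. Ginibre, Some applications of functional integration in statistical mechanics, in *Statistical Mechanics and Quantum Field Theory*, Gordon and Breach, 1971.

[GS] C. Garban, T. Spencer, Continuous symmetry breaking along the Nishimori line, *J. Math. Phys.* 63 (2022).

[MMP] A. Messager, S. Miracle-Solé, C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, *Comm. Math. Phys.* 58 (1978).

[NNSS] P. T. Nam, T. T. Nguyen, I. Stuhl, Y. Suhov, A refined upper bound on the critical temperature for dilute Bose gases, arXiv:2611.21916.

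[O1] OpenAI, Ground-state condensation in the dilute hard-sphere gas, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint, October 2026, github.com/openai/math.

[PS] Y. Peres, A. Sly, Rigidity and tolerance for perturbed lattices, arXiv:1409.4490.

[Ra] B. Ráth, A short proof of the phase transition for the vacant set of random interlacements, *Electron. Commun. Probab.* 20 (2015).

[Sa] D. P. Sankovich, Proof of Bose condensation for weakly interacting lattice bosons, arXiv:1806.01241.

[SPW] P. Stachura, W. Pusz, J. Wojtkiewicz, Non-existence of Bose–Einstein condensation in Bose–Hubbard model in dimensions 1 and 2, arXiv:1908.09188.
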